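\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\bRic}{\overline{\mathrm{Ric}}}
\newcommand{\bD}{\bar D}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title{\textbf{The interior gradient estimate for graphical mean curvature flow
under Ricci lower bounds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
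We consider graphs moving by mean curvature in a product $M\times\R$. We prove
that the sharp interior gradient estimate of Colding and Minicozzi holds with
constants that depend only on the dimension and on a lower bound for the Ricci
curvature of $M$. No bound on sectional curvatures or on volumes is required. As
a consequence, if $\Ric\ge0$, an ancient entire solution whose negative part
grows at most linearly is stationary, and one that is bounded on one side is
constant. The main tool is a monotonicity formula for the electrostatic energy of
solutions of the conjugate heat equation on the moving hypersurface.
\end{abstract}

\tableofcontents

\section{Introduction}

The mean curvature flow of graphs has been studied extensively since the work of
K.~Ecker and G.~Huisken \cite{eh1,eh2}. Let $M$ be a complete, connected
Riemannian manifold of dimension $m\ge2$. The graphs of a smooth function
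$u(\cdot,t)$ move by mean curvature in $M\times\R$ if and only if
\begin{equation}\label{mcf}
 u_t=W\diver\left(\frac{Du}{W}\right),\qquad W=\sqrt{1+|Du|^2}.
\end{equation}
The equation degenerates as $|Du|\to\infty$, so its theory rests on interior
bounds for $W$ in terms of the size of $u$. In $\R^m$ such bounds are due to
Ecker and Huisken \cite{eh2} and to L.C.~Evans and J.~Spruck \cite{es}. The
optimal one, in which $\log W$ is controlled by the square of the height, was
found by T.H.~Colding and W.P.~Minicozzi \cite{cm}.

The curvature of $M$ enters the evolution equation of $W$ only through the Ricci
tensor. This raises the question whether the interior estimate holds under a
lower bound on $\Ric$ alone. We answer it in the affirmative, with the optimal
dependence on the height. Before giving the precise statement, we describe a
consequence for ancient solutions. We write $u_-=\max\{-u,0\}$.

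\begin{theorem}[\textbf{Ancient graphs}]\label{teo_ancient}
Assume that $\Ric\ge0$ on $M$, and let $u$ solve \eqref{mcf} on
$M\times(-\infty,0]$. Fix $o\in M$ and set
\[
 Q_R=B_R(o)\times(-R^2,0],\qquad L=\liminf_{R\to\infty}\frac1R\sup_{Q_R}u_- .
\]
\begin{itemize}
\item[(i)] If $L<\infty$, then $u$ does not depend on $t$, and
$\log W\le C(m)(1+L^2)$.
\item[(ii)] If $L=0$, then $u$ is constant. In particular, every ancient solution
that is bounded from below or from above is constant.
\end{itemize}
\end{theorem}

\begin{remark}
Affine functions on $\R^m$ show that (ii) is sharp. Some growth restriction is
needed in (i), as the translating bowl shows. The analogue of the theorem for the
heat equation is false, because of the positive solution $e^{x_1+t}$.
\end{remark}

\subsubsection*{Gradient estimates and the curvature of the base}

The usual proofs of interior estimates follow N.~Korevaar \cite{korevaar}: one
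multiplies $W$ by a cut-off function and applies the maximum principle. On a
manifold the cut-off is built from the distance $r$ to a point; see
\cite{ols,fls} for recent results on flows. The computation involves the trace of
$D^2r$ on the tangent space of the graph. Where the graph is steep, this is
essentially a trace over $m-1$ directions of $M$, and the Laplacian comparison
theorem says nothing about it. For the same reason, R.~Hamilton's extension
\cite{hamilton} of Huisken's monotonicity formula \cite{huisken} asks for more
than a Ricci bound.

For stationary solutions, this difficulty has received much attention.
E.~Bombieri, E.~De Giorgi and M.~Miranda \cite{bdm} proved that positive entire
minimal graphs over $\R^m$ are constant. H.~Rosenberg, F.~Schulze and Spruck
\cite{rss} extended the result to manifolds with $\Ric\ge0$ and sectional
curvature bounded from below. The last assumption was removed by Q.~Ding
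\cite{ding1} and by G.~Colombo, M.~Magliaro, L.~Mari and M.~Rigoli \cite{cmmr}.
The global gradient bounds in \cite{cmmr}, and in \cite{cmr} for constant mean
curvature, replace $r$ by a potential constructed on the graph itself. Ding also
obtained local estimates that depend on a lower bound for the volume
\cite{ding2}, and the Liouville theorem for minimal graphs with sublinear
negative part \cite{ding3}. The estimates in \cite{cgmr,lixu} use further
information on the curvature or on $D^2r$. Whether linear growth and $\Ric\ge0$
suffice to bound the gradient was left open in \cite{cgmr}.

The graphs in \cite{ding1,cmmr,ding2,ding3} minimize area. A time slice of
\eqref{mcf} does not, and it may cross a unit ball in many sheets. We know of no
previous interior estimate for \eqref{mcf} that depends on $M$ only through a
lower bound for $\Ric$.

\subsubsection*{Main results and strategy}

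Our estimate is local, one-sided, and independent of the gradient at earlier
times.

\begin{theorem}\label{teo_main}
Assume that $\Ric\ge-(m-1)\kappa^2$ on $B_R(o)\subset M$, for some $\kappa\ge0$.
Let $u$ be a smooth solution of \eqref{mcf} on
$Q=B_R(o)\times(t_0-\tau,t_0]$, and set $h=u(o,t_0)-\inf_Qu$. Then
\begin{equation}\label{main}
 \log W(o,t_0)\le
 C\left[1+h^2\left(\frac1{R^2}+\frac1\tau+\kappa^2\right)\right],
\end{equation}
where $C$ depends only on $m$.
\end{theorem}

A barrier argument turns \eqref{main} into a bound in terms of the initial
height, which is the form of the result in \cite{cm}.

\begin{corollary}\label{cor_cm}
Assume that $\Ric\ge-(m-1)\kappa^2$ on $B_R(o)$. Let $u$ be continuous on
$B_R(o)\times[0,t_0]$ and a smooth solution of \eqref{mcf} for $t>0$. If
$0<25\,m\,t_0\le\min\{R^2,\kappa^{-2}\}$, then
\[
 \log W(o,t_0)\le C(m)\left(1+\frac1{t_0}\sup_{B_R(o)}|u(\cdot,0)|^2\right).
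\]
\end{corollary}

\begin{remark}
By the examples in \cite{cm}, the quadratic dependence on the height cannot be
improved, even in $\R^m$. For stationary solutions in $\R^m$ the right dependence
is linear \cite{bdm}. We do not address that refinement here.
\end{remark}

As in \cite{cmmr,cmr}, we localize by solving a linear equation on the graph. In
our case it is the conjugate heat equation. The point is to show that a solution
$\rho$ concentrated near a point keeps a definite part of its mass in a fixed
ball for a definite time. This is Theorem \ref{teo_conf} below. It holds for
arbitrary embedded hypersurfaces moving by mean curvature with a forcing term,
and it requires no bound on their area.

To prove it, we view $\rho$ as a charge on the hypersurface $\Sigma_t\subset N$,
and we consider its ambient potential $F$, defined by
$(1-\bar\Delta)F=\rho\,\di\mu_t$. Suppose for a moment that $N$ and $\Sigma_t$
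are closed and that there is no forcing. Then the computations of Section
\ref{sec_pot} give
\begin{equation}\label{mono}
 \frac{\di}{\di t}\int_N\big(|\bD F|^2+F^2\big)
 =\int_{N\setminus\Sigma_t}\Big(|\bD^2F|^2+\bRic(\bD F,\bD F)-F^2\Big).
\end{equation}
This comes from Reilly's formula \cite{reilly}, applied on both sides of
$\Sigma_t$. The second fundamental form appears on the two sides with opposite
signs, a fact exploited by H.I.~Choi and A.N.~Wang \cite{cw} in their eigenvalue
estimate. The right-hand side of \eqref{mono} involves only the Ricci tensor.
Moreover, it controls in an integral sense the partial trace of the Hessian of a
cut-off function, which is the term that comparison theory misses.

\section{Preliminaries}

\subsection{Moving hypersurfaces}

Let $N$ be a complete manifold of dimension $m+1$, with connection $\bD$,
Laplacian $\bar\Delta$ and Ricci tensor $\bRic$. Let $\Sigma\subset N$ be an
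embedded hypersurface with unit normal $\nu$. We denote by $\nabla$, $\Delta$ and
$\di\mu$ its gradient, Laplacian and measure, and we usually omit measures from
integrals. We set $\II(X,Y)=\langle\bD_XY,\nu\rangle$ and $H=\mathrm{tr}\,\II$.
For a vector field $Y$ along $\Sigma$, $\diver_\Sigma Y$ is the trace of $\bD Y$
on $T\Sigma$. If $\varphi$ is an ambient function and $X$ is tangent to $\Sigma$,
then
\begin{equation}\label{hess}
 \bD^2\varphi(X,\nu)=X(\partial_\nu\varphi)+\II(X,\nabla\varphi),\qquad
 \diver_\Sigma\bD\varphi=\Delta\varphi-H\partial_\nu\varphi .
\end{equation}
If $fY$ has compact support in the interior of $\Sigma$, then
\begin{equation}\label{firstvar}
 -\int_\Sigma f\diver_\Sigma Y=\int_\Sigma\langle\nabla f+Hf\nu,Y\rangle .
\end{equation}

Let now $\{\Sigma_t\}$ be a smooth family of embedded hypersurfaces with normal
velocity $\beta\nu$. The symbol $\partial_t$ always denotes the derivative along
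normal trajectories. Since $\partial_t\di\mu=-H\beta\,\di\mu$, we have
\[
 \partial_t(f\,\di\mu)=(\partial_t^*f)\,\di\mu,\qquad\text{where}\quad
 \partial_t^*f:=\partial_tf-H\beta f .
\]

\subsection{Graphs in a translating frame}

Let $N=M\times\R$, and let $y$ be the coordinate on $\R$. Given a solution $u$ of
\eqref{mcf} and $a\in\R$, let $\Sigma_t$ be the graph of $u(\cdot,t)-at$, with
upward normal $\nu$. Put
\[
 v=\langle\nu,\partial_y\rangle=W^{-1},\qquad q=|\II|^2+\bRic(\nu,\nu).
\]
Then $\beta=H-av$. We recall the standard identities
\[
 \partial_t\nu=-\nabla\beta,\qquad \Delta y=Hv,\qquad |\nabla y|^2=1-v^2,\qquad
 \Delta v=-\langle\nabla H,\nabla y\rangle-qv .
\]
They give
\begin{equation}\label{eq_v}
 (\partial_t-\Delta)v=a\langle\nabla y,\nabla v\rangle+qv,\qquad
 (\partial_t-\Delta)y=-av^2 .
\end{equation}
The gradient term cancels in the equation of $z=ve^{ay/2}$, and we find
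\begin{equation}\label{eq_z}
 (\partial_t-\Delta)z=\left(q-\frac{a^2}2v^2-\frac{a^2}4(1-v^2)\right)z
 \ge\left(q-\frac{a^2}2\right)z .
\end{equation}
When $a=0$ we also have
\begin{equation}\label{eq_H}
 (\partial_t-\Delta)H=qH .
\end{equation}

\subsection{Two consequences of the Ricci bound}

Fix $p\in N$, let $\BB_r$ be the open ball of radius $r$ about $p$ in $N$, and
put $\omega=|\BB_4|$. Assume that
\begin{equation}\label{ricci}
 \RR:=\bRic+m\langle\,,\,\rangle\ge0\qquad\text{on }\BB_{20}.
\end{equation}
Unless we say otherwise, $C$ denotes a positive constant that depends only on $m$
and may change from line to line.

By J.~Cheeger and Colding \cite[Thm.~6.33]{cc}, there exists
$\phi\in C^\infty_c(\BB_2)$ with
\begin{equation}\label{cutoff}
 0\le\phi\le1,\qquad\phi=1\ \text{ on }\BB_1,\qquad
 |\bD\phi|+|\bar\Delta\phi|\le C .
\end{equation}
By L.~Saloff-Coste \cite[Thm.~3.1]{sc}, every $F\in W^{1,2}_0(\BB_4)$ satisfies
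\[
 \|F\|^2_{\frac{2(m+1)}{m-1}}\le C\omega^{-\frac2{m+1}}\int\big(|\bD F|^2+F^2\big).
\]
The inequalities of H\"older and Young then give, for every $\sigma>0$,
\begin{equation}\label{nash}
 \|F\|_2^2\le\sigma\int\big(|\bD F|^2+F^2\big)
 +C\sigma^{-\frac{m+1}2}\omega^{-1}\|F\|_1^2 .
\end{equation}

\section{Single layer potentials and the conjugate heat equation}\label{sec_pot}

This section is devoted to the following confinement estimate.

\begin{theorem}\label{teo_conf}
Assume \eqref{ricci}, and let $0<T\le1$. Let $\{\Sigma_t\}_{t\in[-T,0]}$ be a
smooth family of compact, embedded, two-sided hypersurfaces of $N$, whose
boundaries do not meet $\overline{\BB_4}$. Write their normal speed as
$\beta=H+\gamma$. Let $\rho\ge0$ be a smooth solution of
\begin{equation}\label{conj}
 \partial_t^*\rho+\Delta\rho=26\,\gamma^2\rho
\end{equation}
with $\int_{\Sigma_t}\rho\le1$ for all $t$. Suppose that $\rho(\cdot,0)$ is
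supported in $\BB_1$ and has integral $1$. Then
\begin{equation}\label{conf}
 \int_{\Sigma_{-T}\cap\BB_2}\rho
 +27\int_{-T}^0\int_{\Sigma_t\cap\BB_2}\gamma^2\rho\ \ge\ 1-C\sqrt T .
\end{equation}
\end{theorem}

We first study a single hypersurface, and we return to the flow in Subsection
\ref{sub_proof}.

\subsection{Estimates at a fixed time}

Let $\Sigma$ be one of the hypersurfaces in Theorem \ref{teo_conf}, and let
$0\le f\in C^\infty_c(\Sigma\cap\BB_2)$. The \emph{potential} of $f$ is the
function $F\in W^{1,2}_0(\BB_4)$ such that
\begin{equation}\label{pot}
 \int_{\BB_4}\big(\langle\bD F,\bD\varphi\rangle+F\varphi\big)=\int_\Sigma f\varphi
 \qquad\text{for all }\varphi\in W^{1,2}_0(\BB_4).
\end{equation}
It exists and is unique by the trace inequality. The \emph{energy} of $f$ is
\[
 \EE=\int_{\BB_4}\big(|\bD F|^2+F^2\big)=\int_\Sigma fF .
\]
By the maximum principle, $F>0$ in $\BB_4$ unless $f\equiv0$. In the latter case,
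all the quantities below are understood to be zero. Choosing
$\varphi=\min\{F/\varepsilon,1\}$ and letting $\varepsilon\to0$, we get
\begin{equation}\label{L1}
 \|F\|_1\le\int_\Sigma f .
\end{equation}

We call a function or a vector field on $\BB_4$ \emph{piecewise smooth} if it is
smooth off $\Sigma$ and smooth up to $\Sigma$ from each side. Integrals of its
derivatives over $\BB_4$ are taken over $\BB_4\setminus\Sigma$. The jump
$[\,\cdot\,]$ is the trace from the side into which $\nu$ points, minus the trace
from the other side. For a piecewise smooth field $\Xi$ with compact support,
\begin{equation}\label{div}
 \int_{\BB_4}\diver\Xi=-\int_\Sigma[\langle\Xi,\nu\rangle].
\end{equation}
The same holds if $\Xi$ is multiplied by a Lipschitz function.

By Lemma \ref{lem_reg} in the Appendix, $F$ is continuous and piecewise smooth,
and
\[
 \bar\Delta F=F\ \text{ off }\Sigma,\qquad[\partial_\nu F]=-f .
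\]
We denote by $F_\nu$ the \emph{mean} of the two traces of $\partial_\nu F$. These
traces are $F_\nu\mp f/2$, whence
\begin{equation}\label{jumps}
 [(\partial_\nu F)^2]=-2fF_\nu,\qquad
 [(\partial_\nu F)^3]=-f\left(3F_\nu^2+\tfrac14f^2\right).
\end{equation}

Fix a $1$-Lipschitz function $\xi:N\to[0,1]$ that equals $1$ on $\BB_2$ and
vanishes outside $\BB_3$. We introduce the non-negative quantities
\begin{gather*}
 P=\int_{\BB_4}\xi^2\Big(|\bD^2F|^2+\RR(\bD F,\bD F)\Big),\qquad
 G=\int_{\BB_4}\xi^2\frac{|\bD F|^4}{F^2},\\
 J=\int_\Sigma\frac fF\big(|\nabla F|^2+F_\nu^2\big),\qquad
 \DD=\EE+P+G+J,
\end{gather*}
and the surface integral
\[
 \QQ=2\int_\Sigma\big(\langle\nabla F,\nabla f\rangle+HfF_\nu\big).
\]
Along the flow, $\QQ$ will be the leading term in the derivative of $\EE$. For a
vector field $Y$ with dual $1$-form $Y^\flat$, we set
\[
 \|Y\|_*^2=\int_{\BB_4}\Big(|Y|^2+(\diver Y)^2+|\di Y^\flat|^2\Big).
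\]

\begin{lemma}\label{lem_static}
Under assumption \eqref{ricci}, the following hold.
\begin{itemize}
\item[(i)] $\DD\le18\,\QQ+C\EE$.
\item[(ii)] If $Y$ is continuous, piecewise smooth and compactly supported in
$\BB_2$, then
\[
 \left|\int_\Sigma f\diver_\Sigma Y\right|\le C\sqrt\DD\,\|Y\|_* .
\]
\item[(iii)] If $\int_\Sigma f\le1$, then for every $\lambda>0$
\[
 \sqrt{\DD\EE}\le2\lambda\DD+C\lambda^{-m-4}\omega^{-1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Given a piecewise smooth field $Y$, let $\Xi=\bD_Y\bD F-(\bar\Delta F)Y$. Off
$\Sigma$, the Ricci commutation formula and $\bar\Delta F=F$ give
\begin{equation}\label{divXi}
 \diver\Xi=\langle\bD^2F,\bD Y\rangle+\bRic(\bD F,Y)-F\diver Y .
\end{equation}
Let $Y^\top$ be the part of $Y$ tangent to $\Sigma$. By \eqref{hess}, on each side
of $\Sigma$ we have
\begin{equation}\label{fluxXi}
 \langle\Xi,\nu\rangle=\langle Y^\top,\nabla\partial_\nu F\rangle
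 +\II(Y^\top,\nabla F)-\langle Y,\nu\rangle\big(\Delta F-H\partial_\nu F\big).
\end{equation}
The quantities $\nabla F$ and $\Delta F$ depend only on $F|_\Sigma$, so they do
not jump. In particular, the term with $\II$ has no jump when $Y^\top$ has none.

\smallskip
(i) Take $Y=\bD F$. From \eqref{fluxXi} and \eqref{jumps},
\[
 -\int_\Sigma[\langle\Xi,\nu\rangle]
 =\int_\Sigma\big(\langle\nabla F,\nabla f\rangle-f\Delta F+2HfF_\nu\big)=\QQ .
\]
All jumps are supported in $\spt f$, where $\xi=1$. Applying \eqref{div} to
$\xi^2\Xi$, we get
\begin{align*}
 P&=\QQ+\int_{\BB_4}\xi^2\big(F^2+m|\bD F|^2\big)
   -2\int_{\BB_4}\xi\langle\bD\xi,\Xi\rangle\\
  &\le\QQ+m\EE+2\sqrt{P\EE}+\EE .
\end{align*}
Hence
\begin{equation}\label{estP}
 P\le2\QQ+C\EE .
\end{equation}

To bound $G$ and $J$, we use the integration by parts behind the square root
inequality of P.-L.~Lions and C.~Villani \cite{lv}. Let
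$Z=F^{-1}|\bD F|^2\bD F$. Off $\Sigma$,
\[
 \diver Z=\frac2F\bD^2F(\bD F,\bD F)+|\bD F|^2-\frac{|\bD F|^4}{F^2}.
\]
The jump has a favourable sign because $f\ge0$. Indeed, by \eqref{jumps},
\[
 -[\langle Z,\nu\rangle]=\frac fF\left(|\nabla F|^2+3F_\nu^2+\tfrac14f^2\right).
\]
Applying \eqref{div} to $\xi^2Z$, we find
\[
 G+J\le2\sqrt{PG}+\EE+2\sqrt{G\EE}\le\tfrac12G+4P+5\EE .
\]
Thus $G+J\le8P+10\EE$, so that $\DD\le9P+11\EE$. Now (i) follows from
\eqref{estP}.

\smallskip
(ii) Since $Y$ does not jump, \eqref{fluxXi} gives
$-[\langle\Xi,\nu\rangle]=\langle\nabla f+Hf\nu,Y\rangle$. By \eqref{firstvar},
\eqref{div} and \eqref{divXi},
\begin{align*}
 -\int_\Sigma f\diver_\Sigma Y
 &=\int_{\BB_4}\Big(\langle\bD^2F,\bD Y\rangle+\RR(\bD F,Y)\Big)\\
 &\quad-\int_{\BB_4}\Big(m\langle\bD F,Y\rangle+F\diver Y\Big).
\end{align*}
The second integral is at most $C\sqrt\EE\,\|Y\|_*$ in absolute value. The field
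$Y$ is Lipschitz with compact support, so the integrated Weitzenb\"ock formula
applies:
\[
 \int_{\BB_4}\Big(|\bD Y|^2+\RR(Y,Y)\Big)
 =\int_{\BB_4}\Big((\diver Y)^2+|\di Y^\flat|^2+m|Y|^2\Big)\le m\|Y\|_*^2 .
\]
Since $\RR\ge0$ and $\xi=1$ on $\spt Y$, the Cauchy--Schwarz inequality bounds the
first integral by $\sqrt{mP}\,\|Y\|_*$.

\smallskip
(iii) Choosing $\varphi=\xi F$ in \eqref{pot}, we have
\[
 \EE=\int_{\BB_4}\Big(\xi|\bD F|^2+F\langle\bD F,\bD\xi\rangle+\xi F^2\Big)
 \le\big(\sqrt G+2\sqrt\EE\big)\|F\|_2\le3\sqrt\DD\,\|F\|_2 .
\]
Hence $2\EE\le\lambda^2\DD+9\lambda^{-2}\|F\|_2^2$. We use \eqref{nash} with
$\sigma=\lambda^2/9$, and \eqref{L1}, to obtain
\[
 \EE\le\lambda^2\DD+C\lambda^{-m-3}\omega^{-1}.
\]
The claim follows from $\sqrt{\DD\EE}\le\lambda\DD+\lambda^{-1}\EE$.
\end{proof}

\subsection{The proof}\label{sub_proof}

The energy of $\rho(\cdot,0)$ may be arbitrarily large. We therefore work with the
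part of $\rho$ that lies in an annulus, which vanishes at $t=0$.

\begin{proof}[Proof of Theorem \ref{teo_conf}]
For $j\ge0$, let $I_j=[2^{-j-2},1-2^{-j-2}]$. Choose a smooth
$\theta_j:\R\to[0,1]$ that equals $1$ on $I_j$, is supported in $I_{j+1}$, and
satisfies $|\theta_j'|^2+|\theta_j''|\le C4^j$. With $\phi$ as in \eqref{cutoff},
set $\zeta_j=\theta_j(\phi)$. Then $\zeta_j$ is compactly supported in $\BB_2$ and
vanishes on $\BB_1$. Moreover,
\begin{equation}\label{zeta}
 \zeta_{j+1}=1\ \text{ on }\spt\zeta_j,\qquad
 |\bD\zeta_j|^2+|\bar\Delta\zeta_j^2|\le C4^j .
\end{equation}
At each time, let $F_j$ be the potential of $f_j=\zeta_j^2\rho$, and let
$\EE_j,\DD_j,\QQ_j,J_j$ be the associated quantities. From $f_j\le f_{j+1}$ we get
$F_j\le F_{j+1}$, and therefore
\begin{equation}\label{order}
 \EE_j\le\int_{\Sigma_t}f_{j+1}F_j\le\EE_{j+1}.
\end{equation}

\emph{Step 1: the derivative of the energy.} In this step we drop the index $j$
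from $\zeta_j$, $f_j$ and $F_j$. By Lemma \ref{lem_var} in the Appendix and by
\eqref{conj},
\[
 \tfrac12\EE_j'=\int_{\Sigma_t}\big(F\,\partial_t^*f+\beta fF_\nu\big),\qquad
 \partial_t^*f=-\zeta^2\Delta\rho+26\gamma^2f+\beta\rho\,\partial_\nu\zeta^2 .
\]
An integration by parts gives
\[
 -\int_{\Sigma_t}F\zeta^2\Delta\rho
 =\int_{\Sigma_t}\Big(\langle\nabla F,\nabla f\rangle
 -\rho\langle\nabla F,\nabla\zeta^2\rangle
 +F\langle\nabla\zeta^2,\nabla\rho\rangle\Big).
\]
We put $Y=F\bD\zeta^2$, substitute $\beta=H+\gamma$, and use \eqref{firstvar}.
This yields
\begin{equation}\label{deriv}
\begin{split}
 \tfrac12\EE_j'=\tfrac12\QQ_j&-\int_{\Sigma_t}\rho\diver_\Sigma Y
 +26\int_{\Sigma_t}\gamma^2fF\\
 &+\int_{\Sigma_t}\Big(\gamma fF_\nu+\gamma\rho F\partial_\nu\zeta^2
 -\rho\langle\nabla F,\nabla\zeta^2\rangle\Big).
\end{split}
\end{equation}
By Young's inequality,
\begin{align*}
 |\gamma fF_\nu|&\le\frac1{100}\frac fFF_\nu^2+25\gamma^2fF,\\
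 |\gamma\rho F\partial_\nu\zeta^2|&\le\gamma^2fF+\rho F|\bD\zeta|^2,\\
 |\rho\langle\nabla F,\nabla\zeta^2\rangle|
 &\le\frac1{100}\frac fF|\nabla F|^2+100\rho F|\bD\zeta|^2 .
\end{align*}
The terms with $\gamma^2$ are absorbed by the third term on the right of
\eqref{deriv}. On $\spt\zeta$ we have $\rho=f_{j+1}$, so \eqref{zeta} and
\eqref{order} give
\[
 \int_{\Sigma_t}\rho F|\bD\zeta|^2\le C4^j\EE_{j+1}.
\]
Next, $\diver Y=\langle\bD F,\bD\zeta^2\rangle+F\bar\Delta\zeta^2$ and
$\di Y^\flat=\di F\wedge\di\zeta^2$. Hence $\|Y\|_*\le C4^j\sqrt{\EE_j}$. Note that
only the gradient and the Laplacian of $\zeta$ are used here. Lemma
\ref{lem_static}(ii), applied to $f_{j+1}$, gives
\[
 \left|\int_{\Sigma_t}\rho\diver_\Sigma Y\right|\le C4^j\sqrt{\DD_{j+1}\EE_{j+1}} .
\]
Finally, Lemma \ref{lem_static}(i) implies
$\frac12\QQ_j-\frac1{100}J_j\ge\frac1{60}\DD_j-C\EE_j$. Since
$\EE_j\le\EE_{j+1}\le\DD_{j+1}$, we conclude that
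\begin{equation}\label{diffineq}
 \tfrac1{60}\DD_j\le\tfrac12\EE_j'+C4^j\sqrt{\DD_{j+1}\EE_{j+1}} .
\end{equation}

\emph{Step 2: iteration.} Let $A_j=\int_{-T}^0\DD_j\,\di t$. We claim that
\begin{equation}\label{A0}
 A_0\le C\omega^{-1}.
\end{equation}
Since $f_j=0$ at $t=0$, we have $\int_{-T}^0\EE_j'=-\EE_j(-T)\le0$. We integrate
\eqref{diffineq} and apply Lemma \ref{lem_static}(iii). For some $C_1=C_1(m)$ and
every $\lambda>0$, this gives
\[
 A_j\le C_14^j\big(\lambda A_{j+1}+\lambda^{-m-4}\omega^{-1}\big).
\]
Set $b=4^{m+5}$ and choose $\lambda=(2bC_14^j)^{-1}$. Then
$A_j\le(2b)^{-1}A_{j+1}+Cb^j\omega^{-1}$, and by induction
\[
 A_0\le(2b)^{-j}A_j+2C\omega^{-1}\qquad\text{for all }j .
\]

It remains to check that the first term tends to zero. We write $C_*$ for
constants that may depend on $N$, on the flow and on $\rho$, but not on $j$ or
$t$. In Lemma \ref{lem_static}(i), integrate by parts the first term of $\QQ_j$,
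and apply Young's inequality to the second in order to absorb $J_j/2$. We get
\[
 \DD_j\le C\int_{\Sigma_t}F_j\big(|\Delta f_j|+H^2f_j+f_j\big)
 \le C_*4^j\int_{\Sigma_t\cap\BB_2}F_j .
\]
By the trace inequality,
\[
 \left(\int_{\Sigma_t\cap\BB_2}F_j\right)^2\le C_*\EE_j
 \le C_*\int_{\Sigma_t\cap\BB_2}F_j .
\]
Thus $A_j\le C_*4^j$, and \eqref{A0} follows on letting $j\to\infty$.

\emph{Step 3: conclusion.} Let $\chi=\vartheta(\phi)$, where
$\vartheta:[0,1]\to[0,1]$ is smooth, vanishes on $[0,\frac14]$ and equals $1$ on
$[\frac34,1]$. By \eqref{conj} and \eqref{hess},
\begin{equation}\label{mass}
 \frac{\di}{\di t}\int_{\Sigma_t}\rho\chi
 =\int_{\Sigma_t}\rho\Big(-\diver_\Sigma\bD\chi+\gamma\,\partial_\nu\chi
 +26\gamma^2\chi\Big).
\end{equation}
We have $\rho=f_0$ on $\spt\bD\chi$, and $\|\bD\chi\|_*^2\le C\omega$ by
\eqref{cutoff}. Hence Lemma \ref{lem_static}(ii) and \eqref{A0} give
\[
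 \int_{-T}^0\left|\int_{\Sigma_t}\rho\diver_\Sigma\bD\chi\right|\di t
 \le C\sqrt{\omega TA_0}\le C\sqrt T .
\]
The other two terms in the bracket in \eqref{mass} vanish outside $\BB_2$, and
their sum is at most $27\gamma^2+C$. Since $\int_{\Sigma_0}\rho\chi=1$, integrating
\eqref{mass} over $[-T,0]$ proves \eqref{conf}.
\end{proof}

\section{Gradient bounds and rigidity of ancient graphs}

\subsection{The interior estimate}

We observe the flow from a frame that moves vertically, so fast that at time $-T$
the graph lies above $\BB_2$. Then all of the lower bound in \eqref{conf} must come
from the forcing term, which is proportional to $1/W$.

\begin{proof}[Proof of Theorem \ref{teo_main}]
We may assume that $h<\infty$, $t_0=0$ and $u(o,0)=0$. Let
$r=\min\{R,\sqrt\tau,\kappa^{-1}\}$. We restrict $u$ to $B_r(o)\times(-r^2,0]$ and
rescale parabolically so that $r=20$. It is then enough to prove that $u\ge-h$
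implies
\[
 \log W(o,0)\le C(1+h^2).
\]
After rescaling, $N=M\times\R$ satisfies $\bRic\ge-m$ on $B_{20}(o)\times\R$. In
particular, \eqref{ricci} holds at $p=(o,0)$.

Fix $T=T(m)\in(0,1]$ so that the right-hand side of \eqref{conf} is at least
$1/2$, and put
\[
 a=\frac{h+2}T .
\]
Choose a smooth open set $\Omega$ with $B_5(o)\subset\Omega\Subset B_{20}(o)$. For
$t\in[-T,0]$, let $\Sigma_t$ be the graph of $u(\cdot,t)-at$ over
$\overline\Omega$. Its normal speed is $H+\gamma$ with $\gamma=-av$. We have
$p\in\Sigma_0$. On $\Sigma_{-T}$ we have $y\ge-h+aT=2$, so that
\begin{equation}\label{empty}
 \Sigma_{-T}\cap\BB_2=\emptyset .
\end{equation}

Let $0\le\rho_0\in C^\infty_c(\Sigma_0\cap\BB_1)$ have integral $1$. On
$\overline\Omega\times[-T,0]$, equation \eqref{conj} is linear and backward
parabolic, with smooth coefficients. Let $\rho$ be its solution with
$\rho(\cdot,0)=\rho_0$ and $\rho=0$ on $\partial\Omega$. It is smooth and
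non-negative. Hence its derivative along the outer conormal $\eta$ of
$\partial\Sigma_t$ is non-positive. Since $\rho$ vanishes on the boundary, for
every smooth $\psi\ge0$ we have
\begin{equation}\label{dual}
\begin{split}
 \frac{\di}{\di t}\int_{\Sigma_t}\rho\psi
 &=\int_{\Sigma_t}\rho\big(\partial_t\psi-\Delta\psi+26\gamma^2\psi\big)
   -\int_{\partial\Sigma_t}\psi\,\partial_\eta\rho\\
 &\ge\int_{\Sigma_t}\rho\,(\partial_t-\Delta)\psi .
\end{split}
\end{equation}
The choice $\psi=1$ shows that $\int_{\Sigma_t}\rho\le1$ for $t\le0$. So Theorem
\ref{teo_conf} applies, and by \eqref{empty} it gives
\begin{equation}\label{lower}
 1\le54\,a^2\int_{-T}^0\int_{\Sigma_t\cap\BB_2}v^2\rho .
\end{equation}

Next we choose $\psi=z=ve^{ay/2}$. From \eqref{dual}, \eqref{eq_z} and $q\ge-m$ we
deduce
\[
 \int_{\Sigma_t}\rho z\le e^{m+a^2/2}\int_{\Sigma_0}\rho_0z
 \qquad\text{for }t\in[-T,0].
\]
On $\BB_2$ we have $|y|<2$, and so $v^2\le v\le e^az$. Inserting this in
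\eqref{lower},
\[
 1\le54\,a^2e^{m+a+a^2/2}\int_{\Sigma_0}\rho_0z .
\]
We let $\rho_0$ concentrate at $p$, where $z=1/W(o,0)$. Then
\[
 W(o,0)\le54\,a^2e^{m+a+a^2/2}.
\]
Since $a=(h+2)/T(m)$, this is the required bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cm}]
Let $A=\sup_{B_R(o)}|u(\cdot,0)|$, which we may take to be finite, and let
$r=\sqrt{6mt_0}$. Then $2r<R$ and $\kappa r\le1$. We claim that
\begin{equation}\label{height}
 |u|\le A+2r\qquad\text{on }B_{\sqrt{t_0}}(o)\times[0,t_0].
\end{equation}
Granted this, the conclusion follows from Theorem \ref{teo_main} on that cylinder.

Fix $x\in B_{\sqrt{t_0}}(o)$, and let $d$ be the distance in $M\times\R$ from one
of the two points $(x,\pm(A+2r))$. On the graph of $u(\cdot,t)$, consider
$\psi=d^2+5mt$. Initially $\psi\ge4r^2$. Suppose that $\psi$ reaches the value
$r^2$ at some first time $t\le t_0$. At the point where this happens, $0<d<r$,
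$\bD d=\pm\nu$ and $(\partial_t-\Delta)\psi\le0$. By Calabi's trick, we may assume
that $d$ is smooth there. Because $\bD d$ is normal to the graph, the Laplacian
comparison theorem gives
\[
 (\partial_t-\Delta)\psi=5m-\diver_\Sigma\bD(d^2)=5m-2d\,\bar\Delta d
 \ge5m-2m(1+\kappa d)>0 .
\]
This is a contradiction. Hence $\psi>r^2$ up to time $t_0$, and $d$ never vanishes
on the graph. By the continuity of $u(x,\cdot)$, we obtain \eqref{height}.
\end{proof}

\subsection{Ancient solutions}

Once the gradient is bounded, we estimate $H$ by dividing it by $v-k$ for a small
constant $k$. This is a variant of the argument used for the curvature estimates
in \cite{eh2}.

\begin{proof}[Proof of Theorem \ref{teo_ancient}]
(i) Fix $(x,t)$. For large $R$, the cylinder $B_{R/2}(x)\times(t-R^2/4,t]$ is
contained in $Q_R$. We apply Theorem \ref{teo_main} on it, and let $R\to\infty$
along a sequence that realizes $L$. This gives $\log W(x,t)\le C(1+L^2)$.

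From now on, constants may also depend on $L$. We work on the graphs $\Sigma_t$ of
$u$, so that $a=0$ in \eqref{eq_v}. Let $k=\frac12\inf v>0$. Fix an even integer
$\ell>m$ with $(\ell-1)k\ge2$, and set
\[
 S=H^\ell(v-k)^{1-\ell}\ge0 .
\]
The function $(s_1,s_2)\mapsto s_1^\ell s_2^{1-\ell}$ is convex for $s_2>0$.
Moreover, $\Ric\ge0$ implies $q\ge H^2/m\ge k^2S^{2/\ell}/m$. From \eqref{eq_v} and
\eqref{eq_H} we infer
\begin{equation}\label{eq_S}
 (\partial_t-\Delta)S\le\left(1-\frac{(\ell-1)k}{v-k}\right)qS
 \le-qS\le-\frac{k^2}mS^{1+2/\ell}.
\end{equation}

Let $\zeta(x,t)\in[0,1]$ be a Lipschitz function that equals $1$ on $Q_R$, vanishes
outside $Q_{2R}$, and satisfies $|D\zeta|^2+|\zeta_t|\le CR^{-2}$. Put
$\psi=\zeta^{\ell+1}$. Its derivative along normal trajectories satisfies
$|\partial_t\psi|\le|\psi_t|+|H||D\psi|$. Using \eqref{eq_S} and
$\partial_t\di\mu=-H^2\di\mu$, we compute
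\begin{align*}
 \frac{\di}{\di t}\int_{\Sigma_t}S^2\psi^2
 +\frac{2k^2}m\int_{\Sigma_t}S^{2+2/\ell}\psi^2
 &\le\int_{\Sigma_t}S^2\big(2|\nabla\psi|^2+2\psi\,\partial_t\psi-H^2\psi^2\big)\\
 &\le\int_{\Sigma_t}S^2\big(3|D\psi|^2+2\psi|\psi_t|\big)\\
 &\le\frac C{R^2}\int_{\Sigma_t}S^2\zeta^{2\ell}.
\end{align*}
Since $W$ is bounded, Bishop's theorem shows that the measure $\di\mu\,\di t$ of the
part of the flow over $Q_{2R}$ is at most $CR^{m+2}$. We integrate in time and apply
H\"older's inequality with exponents $(\ell+1)/\ell$ and $\ell+1$. The result is
\[
 \int_{-\infty}^0\int_{\Sigma_t}S^{2+2/\ell}\zeta^{2\ell+2}
 \le CR^{-2(\ell+1)}R^{m+2}.
\]
The right-hand side tends to zero as $R\to\infty$. Hence $H\equiv0$, that is,
$u_t\equiv0$.

\smallskip
(ii) By (i), $u$ is a stationary solution with bounded gradient, and a standard
argument applies (cf.\ \cite{ding3}). The graph metric is uniformly equivalent to
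that of $M$. In the graph metric $u$ is harmonic, and $W-1\ge0$ is subharmonic by
\eqref{eq_v}. The scale invariant Harnack and mean value inequalities of
\cite[Sec.~5]{sc} are therefore available. We use in turn the mean value
inequality with $(W-1)^2\le|Du|^2$, Caccioppoli's inequality, and Harnack's
inequality for $u-\inf_{B_R}u$. For balls centered at $o$, this gives
\[
 \sup_{B_{R/8}}(W-1)^2\le\frac C{|B_{R/4}|}\int_{B_{R/4}}|Du|^2
 \le\frac C{R^2}\Big(\operatorname*{osc}_{B_{R/2}}u\Big)^2
 \le\frac C{R^2}\Big(u(o)-\inf_{B_R}u\Big)^2 .
\]
Since $L=0$, the last term tends to zero along a sequence $R\to\infty$. So
$W\equiv1$ and $u$ is constant. For solutions bounded from above, apply the result
to $-u$.
\end{proof}

\appendix
\section{Appendix}

We prove here the two properties of single layer potentials that were used in
Section \ref{sec_pot}, whose notation we keep.

\begin{lemma}\label{lem_reg}
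The solution $F$ of \eqref{pot} is continuous and piecewise smooth in $\BB_4$. It
satisfies $\bar\Delta F=F$ off $\Sigma$, and $[\partial_\nu F]=-f$.
\end{lemma}

\begin{proof}
Use Fermi coordinates in a tubular neighbourhood of $\spt f$. The equation
$\bar\Delta F_0=F_0$, with Cauchy data $F_0=0$ and $\partial_\nu F_0=-f$ on
$\Sigma$, determines all the normal derivatives of $F_0$ along $\Sigma$. They are
supported in $\spt f$. By Borel's lemma, they are the normal derivatives of a
smooth function with compact support in that neighbourhood. Let $F_0$ equal this
function on the side into which $\nu$ points, and zero elsewhere. Then $F_0$ is
continuous and piecewise smooth, and the distribution
$(1-\bar\Delta)F_0-f\,\di\mu$ is a smooth function. By interior elliptic
regularity, $F-F_0$ is smooth in $\BB_4$.
\end{proof}

\begin{lemma}\label{lem_var}
Let $\{\Sigma_t\}$ be as in Theorem \ref{teo_conf}. Let $f\ge0$ be smooth in space
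and time, and supported in a fixed compact subset of $\BB_2$. Then its energy is a
$C^1$ function of $t$, and
\[
 \EE'=2\int_{\Sigma_t}\big(F\,\partial_t^*f+\beta fF_\nu\big).
\]
\end{lemma}

\begin{proof}
Let $X$ be a smooth time-dependent vector field, compactly supported in $\BB_4$,
that equals $\beta\nu$ on $\Sigma_t\cap\BB_3$. Fix a time $t_1$, and let $\Psi_t$ be
the flow of $X$ with $\Psi_{t_1}=\mathrm{id}$. For $t$ near $t_1$, pull
\eqref{pot} back by $\Psi_t$. It takes the form
$\mathsf a_t(F\circ\Psi_t,\cdot)=\mathsf l_t$. Here $\mathsf a_t$ is the $W^{1,2}$
product of the pulled-back metric, and $\mathsf l_t$ is integration over the fixed
hypersurface $\Sigma_{t_1}$ against $\Psi_t^*(f\,\di\mu)$.

Both $\mathsf a_t$ and $\mathsf l_t$ depend smoothly on $t$ in norm, and
$\mathsf a_t$ is coercive. Hence $\EE=\mathsf l_t(\mathsf a_t^{-1}\mathsf l_t)$ is
smooth, and at $t=t_1$
\[
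 \EE'=2\,\mathsf l'(F)-\mathsf a'(F,F),\qquad
 \mathsf l'(F)=\int_{\Sigma_{t_1}}F\,\partial_t^*f .
\]
Put $e=|\bD F|^2+F^2$. Using $\bar\Delta F=F$ off $\Sigma_{t_1}$, and then
\eqref{div} and \eqref{jumps}, we get
\begin{align*}
 \mathsf a'(F,F)
 &=\int_{\BB_4}\Big(e\diver X-2\langle\bD_{\bD F}X,\bD F\rangle\Big)
  =\int_{\BB_4}\diver\Big(eX-2\langle X,\bD F\rangle\bD F\Big)\\
 &=\int_{\Sigma_{t_1}}\beta\,[(\partial_\nu F)^2]
  =-2\int_{\Sigma_{t_1}}\beta fF_\nu .\qedhere
\end{align*}
\end{proof}

\end{document}
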